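\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithmic}
\usepackage[section]{algorithm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\ord}{\mathsf{ord}}
\newcommand{\key}{\mathsf{key}}
\newcommand{\load}{\mathsf{load}}
\newcommand{\swap}{\mathsf{swap}}
\newcommand{\Err}{\mathsf{Err}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Ot}{\widetilde{O}}

\title{\bf Online Topological Ordering in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that keeps the $n$ vertices of a directed acyclic
graph in topological order while $m$ edges are inserted, in expected total time
$m\log^{O(1)}n$. The best published bounds for this problem are $\Ot(m^{4/3})$ and
$O(n^2\log n)$. The order is explicit: every vertex carries an integer label of
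magnitude $O(n)$, and the expected number of label changes over the whole sequence
is $n\log^{O(1)}n$. Both bounds are optimal up to polylogarithmic factors.

The algorithm is combinatorial and its output is always correct. The bounds hold
for every insertion sequence that does not depend on its random choices.
\end{abstract}

\section{Introduction}
\label{intro}

A topological ordering of a directed acyclic graph (DAG) gives each vertex $v$ a
distinct number $\ord(v)$, so that the numbers increase along every edge. In the
\emph{online}, or incremental, version of the problem, the graph starts with $n$
vertices and no edges. Then $m$ edges arrive one by one, and a topological ordering
must be available after each arrival. One ordering can be computed in linear time,
and the natural question is whether all $m$ of them can be maintained in about the
same time. We show that they can.\footnote{We assume $n\le m\le n^2$, and $\Ot$ hides
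polylogarithmic factors. Expectations are over the random choices of the algorithm,
for an arbitrary insertion sequence fixed in advance and unknown to the algorithm.}

\begin{theorem}
\label{thm1}
There is a Las Vegas algorithm that maintains a topological ordering of an
$n$-vertex DAG under $m$ edge insertions in expected total time $\Ot(m)$.
\end{theorem}

\begin{theorem}
\label{thm2}
Within the same time bound, the values $\ord(v)$ can be stored explicitly as positive
integers of magnitude $O(n)$, and the expected total number of changes to them is
$\Ot(n)$.
\end{theorem}

The problem arises wherever dependencies are discovered during a computation, for
example in incremental circuit evaluation \cite{AHRSZ} and in pointer analysis
\cite{PKH}.

\subsection{Previous Results}

Early algorithms are due to Alpern et al.\ \cite{AHRSZ}, Marchetti-Spaccamela et al.\
\cite{MNR}, Katriel and Bodlaender \cite{KB}, and Ajwani et al.\ \cite{AFM}. Kavitha
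and Mathew \cite{KM}, whose paper is our starting point, obtained the bounds
$O(n^{5/2})$ and $O((m+n\log n)\sqrt m)$. Haeupler et al.\ \cite{HKMST} reduced the
second bound to $O(m^{3/2})$, and Bender et al.\ \cite{BFGT} obtained
$O(m\min(m^{1/2},n^{2/3}))$ and $O(n^2\log n)$. Using random sampling, Bernstein and
Chechik \cite{BC} reached expected time $\Ot(m\sqrt n)$, and Bhattacharya and
Kulkarni \cite{BK} reached $\Ot(m^{4/3})$.

Chen et al.\ \cite{CKLMP} used an interior point method to detect the first cycle
deterministically in time $m\cdot\exp(O(\log^{167/168}m\log\log m))$. Their algorithm
does not maintain a topological ordering, and they leave that problem open.

Ramalingam and Reps \cite{RR} showed that $\Omega(n\log n)$ label changes can be
necessary. Algorithms that only reorder vertices lying between the endpoints of the
new edge need $\Omega(n\sqrt m)$ time \cite{HKMST}.

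\paragraph{Our Results.}
\begin{itemize}
\item Theorem~\ref{thm1} closes, up to polylogarithmic factors, the gap between the
upper bounds and the lower bound $\Omega(m+n\log n)$ that was pointed out in
\cite{KM}. For sparse graphs it improves $\Ot(n^{4/3})$ to $\Ot(n)$. The bound is
also below that of \cite{CKLMP} for the easier problem of cycle detection.
\item Theorem~\ref{thm2} shows that near-optimal time and a near-optimal number of
label changes can be achieved together.
\end{itemize}
The result is asymptotic. We have not optimized the power of the logarithm, and our
choice of parameters makes it larger than one thousand. For $m$ close to $n^2$, the
bound $O(n^2\log n)$ of \cite{BFGT} is better.

Our algorithm tries to learn the final order. Given a set of $s$ vertices, it guesses
their order, enforces the guess on most of them, and hands the others to an instance
of half the size. If too many vertices have to be handed on, then the guess is
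probably wrong on $s/\log^{O(1)}n$ disjoint pairs. We learn from these pairs and
rebuild the instance in time $\Ot(s)$. The main part of the analysis shows that only
$\Ot(m)$ pairs are ever needed.

The learning rule has $O(\log n)$ levels. On each level the vertices are grouped into
cells, and counters order the vertices of a cell. Pairs that the counters keep
failing to separate must, on average, be close in the final order. A random sample of
these pairs exchange tokens, and the tokens define the finer cells of the next level.

Several ingredients have precedents. The counters follow the perceptron rule
\cite{Nov}. The mixing of tokens is modelled on the cut-matching game \cite{KRV}.
Random ranks were used for reachability by Cohen \cite{Coh}, and sampled vertices
were used to split a growing DAG in \cite{BC}. Rebuilding instances of geometrically
decreasing size goes back to \cite{BS}, and Liu \cite{Liu} hands a small set of
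flagged vertices to a recursive instance for incremental shortest paths. Discarding
random bits as soon as they influence the input is the idea of sketch switching
\cite{BJWY}. The only nontrivial results we use without proof are dynamic trees
\cite{ST} and list labeling \cite{IKR}.

\paragraph{Organization of the paper.}
Section~\ref{algo} describes the algorithm for graphs of bounded degree and proves
its correctness. Section~\ref{runtime} bounds its running time. Section~\ref{general}
removes the degree bound and completes the proofs of Theorems~\ref{thm1}
and~\ref{thm2}.

\section{The $\Ot(m)$ Algorithm}
\label{algo}

In this section and the next, $G$ is a DAG with all in-degrees and out-degrees at
most $2$. It starts empty, and an \emph{update} inserts a vertex or an edge. The
vertices are taken from $[N]=\{1,\dots,N\}$, where $N=2^\ell$ exceeds a sufficiently
large absolute constant. We write $u\leadsto v$ if there is a path, possibly of
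length $0$, from $u$ to $v$.

\subsection{Two subroutines}

Let $H$ be a growing DAG with at most $h\le 2N$ vertices and the same degree bound.
Some vertices are declared \emph{sources} when they are inserted. We want to maintain
the vertices reachable from the sources, while preventing a small set of sources from
being responsible for a large part of $H$. To this end we may permanently \emph{drop}
a few sources. The others are \emph{live}.

Fix an integer $F\ge2$, the \emph{budget}. Each source $x$ draws an independent rank
$r(x)\in\{0,\dots,\ell\}$ with $\Pr[r(x)\ge k]=2^{-k}$. A vertex may have an
\emph{owner}, which is a live source that reaches it. A live source $x$ makes an
\emph{offer} to itself and to every out-neighbor of a vertex it owns. The offer to $v$
is \emph{open} if $v$ has no owner or has an owner of rank less than $r(x)$. After
every change to $H$ we run Algorithm~\ref{alg-reach}.

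\begin{algorithm}[h]
\begin{algorithmic}
\WHILE{there is an open offer}
\STATE{-- choose an open offer, from $x$ to $v$, with $r(x)$ as large as possible}
\IF{$x$ already owns $F2^{r(x)}$ vertices}
\STATE{-- drop $x$; the vertices it owned now have no owner}
\ELSE
\STATE{-- make $x$ the owner of $v$}
\ENDIF
\ENDWHILE
\end{algorithmic}
\caption{Reachability with budget $F$.}
\label{alg-reach}
\end{algorithm}

Following a path edge by edge gives this observation:
\begin{itemize}
\item[$(\ast)$] If no source of rank at least $k$ has an open offer, then every vertex
reachable from a live source of rank at least $k$ has an owner of rank at least $k$.
\end{itemize}
So when the loop ends, the owned vertices are exactly those reachable from live
sources. The \emph{trace} is the set of all sources and all vertices that have ever
had an owner.

\begin{lemma}
\label{reach}
For every input sequence chosen independently of the ranks, the following hold at the
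end of the sequence.
\begin{enumerate}
\item[(a)] The expected total time is $O(F\ell^3h)$.
\item[(b)] The expected number of dropped sources is at most $4\ell h/F$.
\item[(c)] For any fixed set $C$ of sources, the expected number of vertices of the
trace that are not reachable from a source outside $C$ is at most $2F\ell|C|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Note that $\Ex\,2^{r(x)}=\ell/2+1\le\ell$.

(a) Vertices become ownerless at most $\sum_xF2^{r(x)}$ times in all. Otherwise the
rank of the owner of a vertex only increases. So there are
$O(\ell(h+\sum_xF2^{r(x)}))$ changes of ownership. Each affects $O(1)$ offers, and it
costs $O(\ell)$ time if the open offers are kept in one list per rank.

(b) For each vertex $v$, list the sources that eventually reach $v$ in the order in
which they begin to do so, breaking ties in a fixed way. For a set $J$ of sources, let
$\load(x,J)$ be the number of lists that contain $x$ with no member of $J$ before it.
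Put $J_{\ell+1}=\emptyset$. For $k=\ell,\dots,0$, call a source $x$ of any rank
\emph{$k$-heavy} if $\load(x,J_{k+1})>F2^k$, and obtain $J_k$ by adding to $J_{k+1}$
the sources of rank $k$ that are not $k$-heavy.

We show by downward induction on $k$ that no member of $J_k$ is dropped. Let
$x\in J_k$ have rank $k$. When an offer from $x$ to $v$ is chosen, $(\ast)$ shows that
no member of $J_{k+1}$ reaches $v$ yet. Hence $v$ is counted in $\load(x,J_{k+1})$.
Dropping $x$ would require $F2^k+1$ such vertices.

It remains to count the sources outside $J_0$. Such a source $x$ is $r(x)$-heavy, and
no source is $\ell$-heavy because $F2^\ell\ge h$. So for some $k$ with
$r(x)\le k<\ell$, the source $x$ is $k$-heavy but not $(k+1)$-heavy. Fix $k$, and
reveal the sources of rank at least $k+2$ together with their ranks. This determines
$J_{k+2}$. Call a remaining source a \emph{candidate} if it is not $(k+1)$-heavy. Each
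candidate independently has rank $k+1$ with probability at least $2^{-k-2}$, and in
that case it belongs to $J_{k+1}$. So each list contributes to $\load(x,J_{k+1})$ for
at most $2^{k+2}$ candidates $x$ in expectation. The expected number of $k$-heavy
candidates is therefore at most $h2^{k+2}/(F2^k)=4h/F$. Now sum over $k$.

(c) A vertex counted here either lies in $C$, or has had owners and all of them lie in
$C$. In the second case it is owned by some $x\in C$ either at the end or at the moment
when $x$ is dropped. So the count is at most $|C|+\sum_{x\in C}F2^{r(x)}$.
\end{proof}

The second subroutine is static.

\begin{lemma}
\label{match}
Given disjoint vertex sets $X,Y$ of $H$, a maximal family of disjoint pairs
$(x,y)\in X\times Y$ with $x\leadsto y$ can be found in time $O(h\log N)$.
\end{lemma}
\begin{proof}
Dynamic trees \cite{ST} maintain a rooted forest under link, cut and find-root
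operations in logarithmic amortized time. Start with isolated vertices, none of them
\emph{dead}. For each $x\in X$ in turn, repeat the following until $x$ is matched or
dead. Let $w$ be the root of $x$. If $w$ is an unmatched vertex of $Y$, match it with
$x$. Otherwise, if $w$ has an out-neighbor that is not dead, make that neighbor the
parent of $w$. Otherwise declare $w$ dead and cut off its children. A dead vertex
reaches no unmatched vertex of $Y$, so the family is maximal. Each edge is linked and
cut at most once.
\end{proof}

\subsection{Our algorithm for processing an update}

The algorithm is a fixed list of \emph{modules}, organized as follows.
\begin{itemize}
\item There are \emph{generations} $j=0,\dots,\ell$. Generation $j$ works on a set
$V_j$ of at most $N/2^j$ vertices and produces $V_{j+1}\subseteq V_j$. The set $V_0$
contains all vertices of $G$.
\item A generation consists of $3\ell$ \emph{passes}. A pass may give up on a vertex,
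or \emph{retire} it, and the next pass then takes over that vertex. Retirement is
permanent.
\item A pass consists of \emph{levels} $1,\dots,L$, where $L=\ell+2$, followed by one
\emph{closing splitter}.
\item A level consists of \emph{trainers} $0,\dots,\ell$, then one \emph{rounder}, then
$\ell(\ell+2)$ \emph{splitters}. The trainers learn, the rounder turns their state
into a guess, and each splitter enforces one bit of the guess.
\end{itemize}
Let $M=O(\ell^5)$ be the total number of modules. When discussing a module of
generation $j$ we write $s=N/2^j$. We use the parameters below. Each of them, or its
reciprocal, is an integer bounded by a polynomial in $\ell$.
\begin{gather*}
\beta=10\ell,\qquad B=(\ell+1)\beta,\qquad \Delta=3B(\ell+1),\qquad
F_1=64\ell M^2,\qquad \eta=\frac1{16\ell^2M^2F_1},\\
W=\frac{4B\Delta M}{\eta},\qquad K=BW,\qquad D=24K\ell^2,\qquad
Z=16LWDK^2\ell,\qquad T=DZ .
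\end{gather*}

The input of a module is a disjoint union of \emph{parts}, each a copy of an induced
subgraph of $G[V_j]$. Some vertices of the input are \emph{terminals}. A vertex of $G$
has at most one terminal copy in the input, and we give both the same name. The first
module of a pass receives $G[V_j]$ as a single part. Its terminals are the vertices
that have been retired in all earlier passes of this generation. Every other module
receives the output of the module before it. A terminal $v$ entering level $i$ has a
\emph{cell} $c_{i-1}(v)$, where $c_0(v)=0$. Terminals in the same part will always
have the same cell.

A module \emph{fails} when a certain count exceeds its limit. It then starts a new
\emph{epoch}: it discards its data, draws fresh random bits, and reads its whole
current input again. Only the token systems, counters and retirements described below
survive from one epoch to the next. Algorithm~\ref{alg-update} processes an update.

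\begin{algorithm}[h]
\begin{algorithmic}
\FOR{$r=1,\dots,M$}
\IF{an earlier module has failed during this update}
\STATE{-- start a new epoch of module $r$}
\ELSE
\STATE{-- give module $r$ the vertices and edges that were added to its input}
\ENDIF
\WHILE{module $r$ fails}
\STATE{-- if it is a trainer, perform its steps (Section~\ref{trainers})}
\STATE{-- start a new epoch of module $r$}
\ENDWHILE
\ENDFOR
\end{algorithmic}
\caption{Processing an update.}
\label{alg-update}
\end{algorithm}

If the last pass of some generation ever retires a vertex, we abandon the modules and
from then on compute each ordering from scratch. This costs $O(N^2)$ time in all, and
we will see that it is very unlikely.

\subsubsection{Tokens.}

Every level of every pass has its own system of tokens. At the outset it draws sets
$[N]=U_0\supset U_1\supset\dots\supset U_\ell$, where $U_{g+1}$ is a uniformly random
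half of $U_g$. The \emph{type} of a token is a pair $(g,x)$ with $x\in U_g$. We call
$g$ its \emph{stage} and $x$ its \emph{origin}, and we order types lexicographically.
Every $v\in[N]$ holds exactly $K$ tokens, initially all of type $(0,v)$. Let
$k_v(\tau)$ be the number of tokens of type $\tau$ that $v$ holds.

In the operation $\swap(u,v,g)$, vertex $u$ gives $v$ one token of the first type
$\tau$ of stage at least $g$ with $k_u(\tau)\ge k_v(\tau)+2$. At the same time $v$
gives $u$ one token by the same rule.

After a swap, each of the two vertices performs \emph{promotions} for as long as it
holds $\beta$ different types of a single stage. It takes the lowest such stage $g'$
and removes one token of each of its first $\beta$ types of that stage. Among their
origins it picks a uniformly random one that lies in $U_{g'+1}$, say $x$. If there is
none, $x$ is the least element of $U_{g'+1}$. It then creates $\beta$ tokens of type
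$(g'+1,x)$. There are no promotions out of stage $\ell$, since $|U_\ell|=1$. So between
swaps a vertex holds fewer than $\beta$ types of each stage, and fewer than $B$ types
in all.

We compare the tokens of two vertices through a few numbers. The \emph{features of
stage $g$} are the following functions of a vertex $v$, with values in
$\{0,\dots,K\}$:
\begin{itemize}
\item for each of the first $\beta\ell$ primes $p$ and each residue $a$, the maximum
of $k_v(g,x)$ over all $x\equiv a\pmod p$, where an empty maximum is $0$;
\item the number of tokens of stage greater than $g$ held by $v$, divided by $B$ and
rounded down.
\end{itemize}
We say that $u$ \emph{exceeds} $v$ at stage $g$ if $f(u)\ge f(v)+2$ for some feature
$f$ of stage $g$. Two vertices \emph{differ at stage $g$} if each exceeds the other at
that stage.

\begin{lemma}
\label{tokens}
If $u$ and $v$ differ at stage $g$, then $\swap(u,v,g)$ is possible. If they differ at
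no stage, then $|k_u(\tau)-k_v(\tau)|\le\Delta$ for every type $\tau$.
\end{lemma}
\begin{proof}
Suppose $f(u)\ge f(v)+2$. If $f$ is a maximum, the type attaining it at $u$ has
$k_u\ge k_v+2$. Otherwise $u$ holds over $B$ more tokens of stage greater than $g$ than
$v$ does. These belong to fewer than $B$ types, so again some type has $k_u\ge k_v+2$.
This proves the first statement.

For the second, let $d_g$ be the number of tokens of stage at least $g$ held by $u$,
minus the same number for $v$. Then $d_0=0$. Fix $g$, and assume by symmetry that $u$
does not exceed $v$ at stage $g$. Then $d_{g+1}<2B$. Consider a type $(g,x)$. The
product of $|x-x'|$ over the other types $(g,x')$ held by $v$ is less than
$2^{\beta\ell}$, so one of our primes $p$ does not divide it. The feature given by $p$
and $x\bmod p$ equals $k_v(g,x)$ at $v$. Hence $k_u(g,x)\le k_v(g,x)+1$.

The differences $k_u(g,x)-k_v(g,x)$, together with $d_{g+1}$, add up to $d_g$. The
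positive ones among these numbers add up to at most $\beta+2B\le3B$. So each of them
has absolute value at most $|d_g|+3B$. The statement follows by induction on $g$.
\end{proof}

\subsubsection{Trainers.}
\label{trainers}

Trainer $g$ of level $i$ passes on its input graph unchanged, except that the vertices
it has retired are not terminals for it or in its output. It keeps integer counters
$z_g(v,x)$, initially $0$, and stores the nonzero ones in a dictionary. For a terminal
$v$ we write $z_g(v)=z_g(v,c_{i-1}(v))$. A pair $(u,v)$ of terminals with $u\leadsto v$
in the input graph is a \emph{conflict}
\begin{itemize}
\item \emph{of the first kind} if $z_g(u)\ge z_g(v)+2$, and otherwise
\item \emph{of the second kind} if $z_g(v)\le z_g(u)+W$ and $u,v$ differ at stage $g$
in the tokens of level $i$.
\end{itemize}
A \emph{step} on a conflict $(u,v)$ decreases $z_g(u)$ by $1$ and increases $z_g(v)$ by
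$1$. A vertex whose counter reaches $\pm Z$ is retired. For a conflict of the second
kind, the step also tosses a fresh coin that shows heads with probability $1/T$. On
heads it performs $\swap(u,v,g)$ if $i<L$, and it retires both $u$ and $v$ if $i=L$.

To watch for conflicts the trainer uses the following pairs $(X,Y)$ of disjoint sets
of terminals, called \emph{tests}:
\begin{align*}
X&=\{z_g\ge t+2\}, & Y&=\{z_g\le t\};\\
X&=\{z_g\ge t,\ f\ge a+2,\ f'\le a'\}, & Y&=\{z_g\le t+W,\ f\le a,\ f'\ge a'+2\}.
\end{align*}
Here $t,a,a'$ are integers with $|t|\le Z$ and $0\le a,a'\le K$, and $f,f'$ are
features of stage $g$. A pair with $u\leadsto v$ is a conflict exactly when $u\in X$
and $v\in Y$ for some test. The number $Q$ of tests is bounded by a polynomial in
$\ell$. Put
\[ F_2=16\ell QM/\eta,\qquad \mu=1/F_2^2 . \]

For each test, the trainer runs Algorithm~\ref{alg-reach} with sources $X$ and budget
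$F_2$. It \emph{marks} the dropped sources and the vertices of $Y$ in the trace. Thus
every conflict has a marked end. The trainer fails if more than $\eta s$ terminals are
marked. It then applies Lemma~\ref{match} to every test, takes the largest family
found, and performs one step on each of its pairs. The pairs are disjoint, so these
steps do not interfere with each other.

\subsubsection{The rounder.}

At the start of an epoch, the rounder of level $i$ draws $\xi$ and $\theta$ uniformly
from $\{1,\dots,W\}$. It passes on its input graph unchanged and gives each terminal
$v$ a new cell and a key. The cell $c_i(v)$ is the origin of the first type $\tau$ with
$k_v(\tau)\ge\theta$. Such a type exists because $K=BW$. The key is
\[
\key(v)=\bigl(y_0(v),\dots,y_\ell(v),\,c_i(v)-1\bigr),
\qquad\text{where}\quad y_g(v)=\bigl\lfloor (z_g(v)+Z+\xi)/W\bigr\rfloor .
\]
As $N$ is large, each entry fits in $\ell$ bits. So a key is a string of $\ell(\ell+2)$
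bits, and we compare keys lexicographically.

The rounder marks $v$ if $W$ divides $z_g(v)+Z+\xi$ for some $g$, or if
$|k_v(\tau)-\theta|\le\Delta$ for some type $\tau$. It fails if it has marked more
than $\eta s$ terminals.

\begin{lemma}
\label{keys}
Let $u\leadsto v$ be terminals in the input of a rounder. If neither is marked by this
rounder or by a trainer of its level, then $\key(u)\le\key(v)$.
\end{lemma}
\begin{proof}
The pair is not a conflict for any of these trainers, so $z_g(u)\le z_g(v)+1$ for all
$g$. Since $W$ does not divide $z_g(u)+Z+\xi$, we get $y_g(u)\le y_g(v)$. Suppose that
equality holds for all $g$. Then $z_g(v)\le z_g(u)+W$ for all $g$, so $u$ and $v$
differ at no stage. By Lemma~\ref{tokens}, and because $u$ is unmarked,
$k_u(\tau)\ge\theta$ holds exactly when $k_v(\tau)\ge\theta$. Hence $c_i(u)=c_i(v)$.
\end{proof}

\subsubsection{Splitters.}

For the $t$-th splitter of a level, the \emph{bit} of a terminal is the $t$-th bit of
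its key. For a closing splitter, every terminal has bit $0$.

A splitter runs Algorithm~\ref{alg-reach} twice with budget $F_1$. One run uses the
input graph, with the terminals of bit $1$ as sources. The other uses the reversed
graph, with the terminals of bit $0$ as sources. Let $R_1,R_0$ be the sets of currently
owned vertices in these runs, and let $S_1,S_0$ be the traces.

In the output, each part $P$ is replaced by two parts, which are copies of the
subgraphs induced by $P\cap S_0$ and $P\cap S_1$. For a terminal of bit $b$, its copy
in $P\cap S_b$ is a terminal, and there are no other terminals. So terminals in the
same part agree on all key bits processed so far. At the end of a level they have the
same cell, as promised.

A vertex of the input is \emph{lost} if it is a dropped source or lies in
$S_0\cap S_1$. The splitter fails if more than $s/(2M)$ vertices are lost. We let
$V_{j+1}$ consist of the vertices whose terminal is lost in the current epoch of some
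splitter of generation $j$.

The output of a module is used only when it is not failing. Hence $|V_{j+1}|\le s/2$,
and in particular $V_{\ell+1}=\emptyset$. Also, a splitter enlarges the graph by at
most $s/(2M)$ vertices, so every input has at most $2s$ vertices.

\subsubsection{Correctness.}

In a splitter, the \emph{side} of a vertex is $1$ if it lies in $R_1$, is $0$ if it
lies in $R_0\setminus R_1$, and is $\frac12$ otherwise. The set $R_1$ is closed under
out-neighbors and $R_0$ under in-neighbors. So sides never decrease along an edge.

Each pass of generation $j$ assigns a \emph{word} to every $v\in V_j$, with one letter
per splitter. Start with the copy of $v$ in the input of the pass. At each splitter
write down its side $b$ and, if $b\neq\frac12$, continue with its copy in the new part
$P\cap S_b$. After a letter $\frac12$, all further letters are $\frac12$. Let
$\lambda_j(v)$ be the concatenation of the words of $v$ over the passes. For
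$v\notin V_j$, let $\lambda_j(v)$ be a symbol larger than all such strings. The
\emph{label} of $v$ is $(\lambda_0(v),\dots,\lambda_\ell(v),v)$, and we order the
vertices lexicographically by label.

\begin{theorem}
\label{correct}
After every update, the labels define a topological ordering of $G$.
\end{theorem}
\begin{proof}
Let $(u,v)$ be an edge. Consider a pass of a generation that contains both ends. As
long as the two words agree and avoid $\frac12$, the two copies lie in the same part
and are joined by an edge. So the word of $u$ is at most the word of $v$. It remains to
find one strict inequality.

Let $j$ be the last generation with $u\in V_j$. If $v\notin V_j$, the first generation
that misses $v$ gives a strict inequality. Otherwise take the first pass of generation
$j$ that has not retired $u$. Throughout this pass $u$ is a terminal and is not lost.
So its side always equals its bit, and the copy followed by its word is its terminal.

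Suppose that $v$ has the same word. Then at the closing splitter a copy of $v$ lies in
the part of $u$ and has side $0$, so it reaches a terminal of that part. No tokens ever
move on level $L$, so $c_L(w)=w$ for every terminal $w$. Thus $u$ is the only terminal
of its part, and $v\leadsto u$ in $G$. This is impossible in a DAG.
\end{proof}

\section{Running Time Analysis}
\label{runtime}

The work consists of (1) running the epochs of the modules, (2) performing steps, and
(3) recomputing labels. For the analysis we let the modules continue even if a last
pass retires a vertex. We rely on two properties of Algorithm~\ref{alg-update}.

\medskip\noindent
{\bf (P1)} \emph{The behavior of a module does not depend on the random bits of later
modules.} Here the bits that select $U_{g+1}$ inside $U_g$, and the choices of origins
in promotions out of stage $g$, count as bits of trainer $g+1$.

The only point to check concerns the tokens, which the trainers of a level share. The
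features of stage $g$ are determined by the tokens of stages at most $g$, since every
vertex holds exactly $K$ tokens. Later trainers never move these tokens. Swaps and
promotions treat lower stages first, so their effect on stages at most $g$ does not
depend on the higher stages.

\medskip\noindent
{\bf (P2)} \emph{During an epoch of a module its input graph only grows, and the
terminal status, cell, key, counters and tokens that it reads for a vertex do not
change.} Indeed, any other change is caused by a failure of this module or an earlier
one, and such a failure ends the epoch.

\medskip
Call a failure \emph{productive} if it is a failure of a trainer that leads to at least
$\mu s$ steps, and \emph{accidental} otherwise.

\begin{lemma}
\label{epoch}
Condition on everything that happens before an epoch of a module starts. The module
spends expected time $\Ot(s)$ on this epoch, apart from steps. The probability that the
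epoch ends with an accidental failure of this module is at most $1/M$.
\end{lemma}
\begin{proof}
Condition also on all random bits of the earlier modules. By (P1) and (P2), this fixes
the growing input that the module would receive, if it never failed, until an earlier
module fails or the updates end. The fresh bits of the epoch are independent of this
input. We may imagine running the module on all of it, ignoring its own failure. The
time bound now follows from Lemmas~\ref{reach}(a) and~\ref{match} with $h=2s$.

Marks and losses are never undone within an epoch. By Markov's inequality it suffices
to show that their expected number is at most a $1/M$ fraction of the limit, at the
last moment when a failure could be accidental.

\emph{Trainer.} Once some test has $2\mu s$ or more disjoint conflicts, any failure is
productive, because a maximal family has at least half the maximum size. Consider the
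last moment at which this is not yet so; if there is none, there is nothing to prove.
For each test, a fixed set $C$ of at most $4\mu s$ terminals then meets all its
conflicts. A vertex of $Y$ either lies in $C$ or is not reachable from $X\setminus C$.
By Lemma~\ref{reach}(b,c), the expected number of marks is at most
\[ Q\,(8\ell s/F_2+8F_2\ell\mu s)=\eta s/M . \]

\emph{Rounder.} The counts $k_v(\tau)$ of a terminal take at most $B$ values, including
$0$. So it is marked with probability at most
$(\ell+1+B(2\Delta+1))/W\le4B\Delta/W=\eta/M$. There are at most $s$ terminals.

\emph{Splitter.} The two runs drop at most $16\ell s/F_1=s/(4M^2)$ sources in
expectation. A closing splitter has $S_1=\emptyset$ and loses nothing else. For any
other splitter, let $C$ be the set of terminals marked by the trainers and the rounder
of its level at the end of the fixed input. This set is fixed by our conditioning, and
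$|C|\le(\ell+2)\eta s\le2\ell\eta s$.

Suppose a terminal $u$ of bit $1$ reaches a terminal $v$ of bit $0$. They lie in one
part, so their earlier bits agree and $\key(u)>\key(v)$. The path is a copy of a path
in the input of the rounder, so Lemma~\ref{keys} shows that $u$ or $v$ lies in $C$.
Hence every vertex of $S_0\cap S_1$ is counted by Lemma~\ref{reach}(c) in one of the two
runs, and
\[ \Ex|S_0\cap S_1|\le2F_1\ell|C|\le s/(4M^2). \]
In all, at most $s/(2M^2)$ vertices are lost in expectation.
\end{proof}

The next lemma is proved in Section~\ref{main-lemma}.

\begin{lemma}
\label{steps}
In each generation, the expected total number of steps is $\Ot(N)$, and the probability
that the last pass ever retires a vertex is at most $3N^{-2}$.
\end{lemma}

\begin{lemma}
\label{total}
The expected running time of the algorithm and the expected number of label changes are
$\Ot(N)$.
\end{lemma}
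\begin{proof}
Let $e_r$ be the expected number of epochs of module $r$, with $e_0=1$, and let $p_r$
be its expected number of productive failures. An epoch of module $r$ starts either
because module $r-1$ has started one or because module $r$ has failed. By
Lemma~\ref{epoch},
\[ (1-1/M)\,e_r\le e_{r-1}+p_r . \]
(To see that $e_r$ is finite, count only the first $t$ epochs and let $t\to\infty$.)
Since $(1-1/M)^{-M}\le4$, we get $e_r\le4(1+p_1+\dots+p_r)$.

Let $s$ be the size parameter of module $r$. Earlier modules have parameters at least
$s$, so each productive failure in this sum leads to at least $\mu s$ steps.
Lemma~\ref{steps} gives $e_r=\Ot(N/s)$. By Lemma~\ref{epoch}, all epochs of module $r$
take expected time $\Ot(N)$, and there are only $M$ modules. A step, with its
promotions, takes time $\Ot(1)$. Setting up the token systems takes time $\Ot(N)$.

The label of $v$ can change only when a copy of $v$ is created, is discarded, or has a
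change of ownership. Recomputing it takes time $\Ot(1)$, which we charge to that event.
Finally, we abandon the modules with probability $O(\ell N^{-2})$, which adds $O(\ell)$
to both expectations.
\end{proof}

\subsection{Proof of Lemma~\ref{steps}}
\label{main-lemma}

Fix a bijection $\sigma:[N]\to[N]$ that is a topological ordering of the final graph,
and put $\sigma(0)=0$. The \emph{gap} of a step on $(u,v)$ is $\sigma(v)-\sigma(u)$. It
is at least $1$, because $u\ne v$ and $u\leadsto v$ in $G$.

Fix a generation and one of its passes. Let $\nu$ be the number of vertices that are
ever terminals in this pass. We will show that the pass retires about half of them at
most. All counts below refer to the entire update sequence.

\begin{claim}
\label{count}
The expected number of steps in the pass is $\Ot(N)$. The expected number of vertices
retired because a counter reaches $\pm Z$ is at most $\Ex\nu/4$.
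\end{claim}
\begin{proof}
Consider a level $i<L$, and the sum of $k_v(\tau)^2$ over the $\nu$ vertices and all
types. It starts at $K^2\nu$. Moving a token from a count $p$ to a count $q\le p-2$
lowers it by at least $2$, so a swap lowers it by at least $4$. A promotion raises it
by at most $2K\beta$. There are at most $K\ell\nu/\beta$ promotions, since each raises
the sum of the stages of all tokens by $\beta$. So the coins of this level show heads
at most $K^2(1+2\ell)\nu/4\le K^2\ell\nu$ times. The same bound holds on level $L$,
where each head retires two terminals of its trainer. Hence the expected number of
steps of the second kind on any level is at most $TK^2\ell\,\Ex\nu$.

Now consider the sum of the squares of all counters of the pass. A step on $(u,v)$
changes it by $2(z_g(v)-z_g(u))+2$. This is at most $-2$ for the first kind, and at
most $4W$ for the second kind. The sum starts at $0$, so steps of the first kind are at
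most $2W$ times as numerous as those of the second kind. This proves the first
statement.

A counter that reaches $\pm Z$ never changes again. So the expected number of such
counters is at most $4W\cdot LTK^2\ell\,\Ex\nu/Z^2=\Ex\nu/4$.
\end{proof}

It remains to bound the retirements caused by heads on level $L$. Let $\Gamma_i$ be the
sum of the gaps of the steps on level $i$ whose coin shows heads. The \emph{error} of a
token with origin $x$, while held by $v$, is $|\sigma(v)-\sigma(x)|$. For $i\ge1$ put
\[ \Err_i=\sum_{(v,x)}|\sigma(v)-\sigma(x)|, \]
where the sum is over all pairs such that $v$ at some time holds a token of origin $x$
on level $i$. Put $\Err_0=N\nu$.

\begin{claim}
\label{gaps}
$\Ex\,\Gamma_i\le\frac{\ell+1}{D}\,\Ex\,\Err_{i-1}$ for $1\le i\le L$.
\end{claim}
\begin{proof}
The two ends of a conflict lie in one part, so they have the same cell $x$. A step of
trainer $g$ on this conflict therefore increases
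\[ \sum_{v,x}z_g(v,x)\,\bigl(\sigma(v)-\sigma(x)\bigr) \]
by exactly its gap. We have $|z_g(v,x)|\le Z$, and $z_g(v,x)$ is nonzero only if $x$
has been the cell $c_{i-1}(v)$. So the sum is at most $Z\,\Err_{i-1}$. Thus the gaps of
all steps on level $i$ add up to at most $(\ell+1)Z\,\Err_{i-1}$. All gaps are
positive, and each step is counted in $\Gamma_i$ with probability at most $1/T$, by a
coin tossed after its pair has been chosen. The claim follows from $T=DZ$.
\end{proof}

\begin{claim}
\label{errors}
$\Ex\,\Err_i\le6K\ell\,\Ex\,\Gamma_i+N^{-3}$ for $1\le i<L$.
\end{claim}
\begin{proof}
A vertex obtains a token either by creating it or by receiving it in a swap. We bound
the two contributions in turn.

Let $P_g$ be the total error of the tokens of stage $g$ at the moments they are
created, so $P_0=0$. Let $P'_g$ be the total error of the tokens of stage $g$ that are
removed by promotions, at the moments of their removal. Moving a token changes its
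error by at most the gap of the step. Hence $P'_g\le P_g+\gamma_g$, where $\gamma_g$ is
the sum of the gaps over all moves of tokens of stage $g$. Note that
$\sum_g\gamma_g=2\Gamma_i$.

Condition on the random bits of all modules up to trainer $g$ of this level. By (P1)
and its proof, this fixes $U_g$ and the tokens removed in every promotion out of stage
$g$, while $U_{g+1}$ is still a uniformly random half of $U_g$. Consider one such
promotion. With probability at most $2^{-\beta}=N^{-10}$, none of its $\beta$ origins
lies in $U_{g+1}$. By symmetry, each of the $\beta$ origins is chosen with probability
at most $1/\beta$. So the expected error of the $\beta$ new tokens is at most the error
of the removed tokens plus $\beta N^{-9}$. At most $KN$ tokens of stage $g+1$ are ever
created, so
\[ \Ex P_{g+1}\le\Ex P'_g+KN^{-8}\le\Ex P_g+\Ex\gamma_g+KN^{-8}. \]
For $P=\sum_gP_g$ this gives
\begin{equation}
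\label{created}
\Ex P\le2\ell\,\Ex\,\Gamma_i+\ell^2KN^{-8}.
\end{equation}

For the tokens received in swaps we use the potential
\[ \Psi=\sum_v\sum_{(g,x)}k_v(g,x)^2\,|\sigma(v)-\sigma(x)|, \]
which starts at $0$ and is never negative. A promotion raises $\Psi$ by at most $2K$
times the total error of the tokens it creates. Suppose a token moves across a gap $d$,
from a count $p$ to a count $q\le p-2$, and arrives with error $b$. Its previous error
was at least $b-d$, so $\Psi$ changes by at most
\[ (2q+1)b-(2p-1)(b-d)\le-2b+2Kd . \]
Summing over all moves and promotions, the errors on arrival add up to at most
$2K\Gamma_i+KP$. Therefore $\Err_i\le2K(\Gamma_i+P)$. The claim follows from
(\ref{created}), as $N$ is large.
\end{proof}

We can now finish the proof of Lemma~\ref{steps}. Since $D=24K\ell^2$,
Claims~\ref{gaps} and~\ref{errors} give
\[ \Ex\,\Err_i\le\tfrac12\,\Ex\,\Err_{i-1}+N^{-3}\qquad(1\le i<L). \]
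As $L-1=\ell+1$ and $\Err_0=N\nu$, we get $\Ex\,\Err_{L-1}\le\Ex\nu/2+2N^{-3}$. Each
head on level $L$ retires two vertices and adds at least $1$ to $\Gamma_L$. By
Claim~\ref{gaps} and $(\ell+1)/D\le1/4$, these heads retire at most $\Ex\nu/4+N^{-3}$
vertices in expectation.

Together with Claim~\ref{count}, the pass retires at most $\Ex\nu/2+N^{-3}$ vertices in
expectation. Only these can be terminals in the next pass, and $\nu\le N$ in the first
pass. So the last of the $3\ell$ passes retires at most
$N2^{-3\ell}+2N^{-3}\le3N^{-2}$ vertices in expectation. The bound on the number of
steps follows by summing Claim~\ref{count} over the passes. \qed

\section{The Algorithm for General Graphs}
\label{general}

We now prove Theorems~\ref{thm1} and~\ref{thm2}. Assume first that $m$ is known.

\paragraph{Bounding the degrees.}
Replace each vertex $v$ by a directed path of $k=\lceil m/n\rceil$ vertices, and choose
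one of them uniformly at random as the \emph{representative} of $v$. To insert an edge
$(u,v)$, add a new last vertex to the path of $u$, add a new first vertex to the path
of $v$, and join the former to the latter. The resulting graph is a DAG with $O(m)$
vertices and all in-degrees and out-degrees at most $2$. We run the algorithm of
Section~\ref{algo} on it with $N=O(m)$.

For every edge $(u,v)$, the representative of $u$ reaches that of $v$. By
Theorem~\ref{correct}, the labels of the representatives therefore order the original
graph topologically. By Lemma~\ref{total}, the expected time is $\Ot(m)$. The run does
not depend on the choice of representatives, so their labels change $\Ot(m)/k=\Ot(n)$
times in expectation.

\paragraph{Integer labels.}
We keep the representatives in a balanced search tree sorted by label. After each
insertion we remove those whose labels have changed and insert them again. We make the
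same changes in a list labeling structure \cite{IKR}. Such a structure keeps a list of
at most $n$ items in order in an array of size $O(n)$, with $O(\log^2n)$ amortized time
and item moves per insertion or deletion. Let $\ord(v)$ be the array position of the
representative of $v$. These values change $\Ot(n)$ times in expectation.

If $m$ is unknown, we start with the estimate $n$ and double it whenever it is
exceeded. At each doubling we replay all insertions in a new instance and then rebuild
the array. The running times form a geometric series, and the rebuilds add
$O(n\log n)$ changes of $\ord$. This proves Theorems~\ref{thm1} and~\ref{thm2}. \qed

\paragraph{Insertions that create a cycle.}
The promise of acyclicity can be checked at no asymptotic cost. While an update is
being processed, run a depth-first search of the whole graph at the same speed, and
stop if it finds a cycle. If the update finishes first, abandon the search and inspect
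the new edges and the edges at vertices whose labels changed. If all of them point
forward, the graph is acyclic. If one does not, Theorem~\ref{correct} shows that there
is a cycle.

\paragraph{Conclusions.}
A topological ordering can be maintained explicitly under $m$ edge insertions in
expected time $\Ot(m)$, with $\Ot(n)$ expected label changes. Two questions remain. One
is whether the power of the logarithm can be made small. The other is whether the same
bounds hold deterministically, or against an adversary who chooses edges after seeing
the current order. Our analysis does not cover such an adversary, because
Lemma~\ref{epoch} and Claim~\ref{errors} need the insertions to be independent of the
random bits.

\end{document}
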